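\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\VR}{\mathsf{VR}}
\newcommand{\NLC}{\mathsf{NLC}}
\newcommand{\LH}{\mathsf{LH}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\edg}{\mathsf{edge}}
\newcommand{\link}{\mathsf{link}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Khh}{\overrightarrow{K}_{h,h}}
\newcommand{\spn}[1]{\langle #1\rangle}
\let\phi\varphi

\title{The monadic second-order definability of sets of graphs\\
is efficient recognizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
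Sets of finite graphs that are definable in monadic second-order logic are
recognizable, and the converse is now known for sets of bounded clique-width.
It fails when the width is unbounded. We determine what must be added to
recognizability to obtain a characterization valid for all finite graphs. A
set of graphs is definable in order-invariant monadic second-order logic if
and only if it is recognized by an automaton on graph expressions whose states
have elementary length in the number of ports and whose transitions belong to
the linear-time hierarchy. For ordered graphs this characterizes plain monadic
second-order logic, and for planar graphs its counting extension. The proof
rests on two results that involve no width parameter: a single formula
decomposes every ordered graph with respect to cuts of all ranks at once, and
arithmetic is definable on highly connected sets of vertices. We derive a
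Myhill--Nerode criterion for definability, and a complexity-theoretic
obstacle to separating edge set quantification from vertex set quantification
on ordered graphs without large complete bipartite subgraphs.
\end{abstract}

\section{Introduction}

A set of finite words or of finite trees is accepted by a finite automaton
exactly when it is defined by a sentence of monadic second-order (MS) logic
\cite{Buchi,TW}. One direction of this theorem turns specifications into
algorithms. The other one says that the logic misses nothing that a
finite-state device can do.

In the case of graphs, automata read expressions that build a graph from
labelled pieces. Infinitely many operations are needed. They are sorted by the
number of labels (\emph{ports}) that they use, and a set of graphs is
\emph{recognizable} if finitely many states suffice for each sort. Courcelle
and Weil \cite{CW} showed that this notion is insensitive to many changes in
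the choice of operations. Courcelle \cite{C1,C10} proved that definable sets
are recognizable. This holds for MS logic, for its extension CMS by modular
counting, and for \emph{order-invariant} MS logic, where a sentence may use a
linear order of the vertices provided that its truth does not depend on it.

Courcelle conjectured a converse for sets of bounded tree-width, and
Boja\'nczyk and Pilipczuk \cite{BP} proved it. It was extended to bounded
linear clique-width by Boja\'nczyk, Grohe and Pilipczuk \cite{BGP}, to
rank-width two by Kalampakas \cite{Kal}, and recently to bounded clique-width
by Siebertz \cite{Sie}. In all these results the sentence depends on a bound
on the width, and only finitely many sorts matter.

Without such a bound the converse is false. There are uncountably many
recognizable sets of grids, so that no logic describes all recognizable sets
\cite[Remark 6.8]{CW}. The question is then to tell \emph{which} recognizable
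sets are definable. Courcelle and Weil suggest, at the end of their paper,
automata over infinite signatures that call subroutines on the parts of a
graph that cannot be decomposed. The fly-automata of Courcelle and Durand
\cite{CD} also compute their transitions, and they go beyond MS logic. We show
that two resource bounds on automata of this kind yield exactly the definable
sets.

Both bounds are visibly necessary. A sentence distinguishes only an elementary
number of kinds of pieces with $k$ ports. And it can be evaluated with a
bounded number of alternating guesses of one bit per vertex, that is, in the
linear-time hierarchy $\LH$. Our main theorem says that there is no third
obstacle to definability. The results of the paper are:

1) a set of finite graphs is definable in order-invariant MS logic if and only
if it is recognized by an automaton with states of elementary length and
transitions in $\LH$ (Theorem~\ref{main}),

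2) one MS formula defines, in every ordered graph, a decomposition that is
adapted to the cuts of every rank (Theorem~\ref{decomposition}),

3) equality of cardinalities is MS definable on every set of vertices that is
unbreakable with an elementary bound (Theorem~\ref{counting}),

4) a set of graphs in $\LH$ (for instance in $\NL$) is definable as soon as
its syntactic congruence has representatives of elementary size
(Theorem~\ref{nerode}).

\medskip

To our knowledge, 1) is the first characterization of this kind that holds on
all finite graphs. Order-invariant logic cannot be replaced in it by CMS
logic, which is strictly weaker by a theorem of Ganzow and Rubin \cite{GR}.
Where the two logics agree, we obtain a characterization of CMS logic. This is
the case of planar graphs, by a theorem of Elberfeld, Frickenschmidt and Grohe
\cite{EFG}.

We now describe the proof. A sentence has to guess a run of the automaton on
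some expression for the graph, and to check it. It therefore needs a
decomposition, room to write states of unbounded length, and arithmetic to
check the transitions. Section~\ref{sec:automata} gives the definitions, and
Section~\ref{sec:rank} collects facts on cut-rank.

The decomposition is built in Section~\ref{sec:decomposition}. For each
initial segment of the order, we cut the graph along the largest minimum cuts
between the subsets of this segment. Partitioning a graph by all minimum cuts
between terminals is the idea behind the mimicking networks of Hagerup et
al.\ \cite{HKNR}. What we use is that, as the segment grows, these partitions
form a tree whose definition involves no induction. The constructions of
\cite{BP,BGP,Sie} do not need an order, but they use inductions whose depth
grows with the width.

Arithmetic is obtained in Section~\ref{sec:counting}. We start from the
independent sets of a tangle, as in Robertson and Seymour \cite{RS}, and
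amplify by binary counters, as in Stockmeyer \cite{Sto} and Matz, Schweikardt
and Thomas \cite{MST}. Unbreakable graphs already play a role in algorithms
for CMS properties, see Lokshtanov et al.\ \cite{LRSZ}.

In Section~\ref{sec:proof}, we group the nodes of the decomposition so that
each group is large enough to hold a state, and connected enough to carry
arithmetic. This proves the main theorem. Section~\ref{sec:consequences}
contains its consequences, one of which concerns a problem raised in
\cite[Section 6.4]{CW} on edge set quantifications. An appendix recalls the
logical description of $\LH$.

\section{Automata on graph expressions}\label{sec:automata}

\subsection{Graphs and substitutions}

We fix an integer $d\ge1$, and we let $\delta=d+1$ and $[k]=\{1,\dots,k\}$. A
\emph{graph} is a finite non-empty set $V$ with binary relations
$\edg_1,\dots,\edg_d$, considered up to isomorphism. For $d=1$ these are the
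simple directed graphs, possibly with loops. Larger values of $d$ accommodate
labels, linear orders and incidence graphs. A \emph{$k$-graph} is a graph with
a mapping from $V$ to $[k]$, which gives the \emph{port} of each vertex.
Graphs are identified with $1$-graphs.

Let $m\ge 1$ and $\Omega=\{(i,p)\mid i\in[m],\ p\in[k_i]\}$. A
\emph{substitution} $\sigma$ of type $(k_1,\dots,k_m)\to k$ is given by a
mapping $\rho\colon\Omega\to[k]$ and by binary relations $J_1,\dots,J_d$ on
$\Omega$ that only relate pairs with different first components. If each $H_i$
is a $k_i$-graph, the $k$-graph $\sigma(H_1,\dots,H_m)$ is obtained from their
disjoint union as follows. Whenever $J_r$ relates $(i,p)$ to $(j,q)$, we add
an $r$-edge from each vertex of $H_i$ with port $p$ to each vertex of $H_j$
with port $q$. The ports are then renamed by $\rho$.

Substitutions generalize both the operations $\otimes_J$ and the modular
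compositions of \cite[Sections 4.4 and 8]{CW}; for algebras with operations of
unbounded arity, see also \cite{Boj}. \emph{Terms} are built from
substitutions and from the $2^d$ one-vertex $1$-graphs, taken as constants.
Every $k$-graph is the value of a term.

\subsection{Automata and recognizability}

An \emph{automaton} consists of a function $e$ with $e(k)\ge k$, the
\emph{states} of sort $k$ being the words of $\{0,1\}^{e(k)}$, of a state for
each constant, of a transition mapping
$$\{0,1\}^{e(k_1)}\times\dots\times\{0,1\}^{e(k_m)}\longrightarrow
\{0,1\}^{e(k)}$$
for each substitution of type $(k_1,\dots,k_m)\to k$, and of a set of
accepting states of sort $1$. It evaluates terms from the leaves to the root.
It \emph{recognizes} a set of graphs $L$ if the terms of sort $1$ that it
accepts are exactly those whose value is in $L$.

A \emph{test} for $k$-graphs is a mapping $H\mapsto\sigma(H)$ or
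$H\mapsto\sigma(H,K)$, where $\sigma$ is a substitution with result of sort
$1$ and $K$ is fixed. Two $k$-graphs are \emph{$L$-equivalent} if every test
sends both or neither into $L$. A composition of substitutions is a
substitution, and all arguments but one of a substitution can be grouped into
a single argument. Hence $L$-equivalence is a congruence.

\begin{proposition}
Let $d=1$. A set of graphs is $\VR$-recognizable, in the sense of \cite{CW},
if and only if it is recognized by an automaton.
\end{proposition}

\begin{proof}
Substitutions are derived from the $\VR$-operations. So if $L$ is
$\VR$-recognizable, then $L$-equivalence has finitely many classes of each
sort, and these can serve as states. Conversely, if an automaton recognizes
$L$, two terms with the same state have $L$-equivalent values, so that there
are again finitely many classes of each sort. A graph with ports in a set $P$,
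in the sense of \cite{CW}, can be viewed as a $2^{|P|}$-graph, and the
operations of the signature $\NLC$ then become substitutions. Thus $L$ is
$\NLC$-recognizable, and it is $\VR$-recognizable by
\cite[Proposition 4.9]{CW}.
\end{proof}

\subsection{Logic and complexity}

An \emph{ordered} graph is a graph with a linear order $<$ of its vertices.
Unless otherwise stated, formulas are MS formulas on ordered graphs. We say
that a set of graphs $L$ is \emph{order-invariantly definable} if there is a
sentence $\phi$ such that, for every graph $G$ and every order $<$ on it,
$(G,<)\models\phi$ if and only if $G\in L$.

A class of finite ordered relational structures belongs to $\LH$ if it is
defined by a condition
$$\exists X_1\,\forall X_2\cdots Q X_q\quad R(X_1,\dots,X_q),$$
where $q$ is fixed, the $X_j$ range over subsets of the domain, and $R$ is an
$\NL$ property of the structure and of these sets. On words, this is the usual
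linear-time hierarchy \cite{Wra,MO}. Note that the guesses are linear in the
size $n$ of the domain, even if there are binary relations. The class $\LH$
contains $\NL$. It is closed under Boolean operations, under quantification
over words of length $O(n)$, and under logarithmic-space reductions that
produce structures with $O(n)$ elements. A set of graphs is in $\LH$ if the
class of its ordered versions is.

The following fact is classical, and is proved in the appendix. Addition
refers to the identification of the ordered domain with $\{0,\dots,n-1\}$.

\begin{lemma}\label{LH}
A class is in $\LH$ if and only if it is definable in MS logic with addition.
\end{lemma}

\subsection{Efficient automata}

A function is \emph{elementary} if it is bounded by a tower of exponentials of
fixed height. Elementary bounds are always taken to be non-decreasing.

Let $\sigma$ be of type $(k_1,\dots,k_m)\to k$, and let $a_1,\dots,a_m,a$ be
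binary words with $|a_i|\ge k_i$ and $|a|\ge k$. We describe these data by an
ordered structure $T(\sigma;a_1,\dots,a_m;a)$, whose domain is the set of
positions of the word $a_1\cdots a_m a$. Unary relations give the letters, the
first position of each of the $m+1$ factors, and the \emph{port positions},
which are the first $k_i$ positions of each $a_i$ and the first $k$ positions
of $a$. The relations $J_r$ and $\rho$ are given as binary relations between
port positions.

An automaton is \emph{efficient} if $e$ is elementary, and if the class of
structures $T(\sigma;a_1,\dots,a_m;a)$ such that the $a_i$ are states and the
transition of $\sigma$ maps them to $a$ is in $\LH$. A set of graphs is
\emph{efficiently recognizable} if it is recognized by an efficient automaton.

\begin{theorem}\label{main}
A set of finite graphs is order-invariantly definable if and only if it is
efficiently recognizable.
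\end{theorem}

This theorem is proved in Section~\ref{sec:proof}. Remark~\ref{sharp} shows
that neither of the two bounds follows from recognizability.

\section{Technical results on cut-rank}\label{sec:rank}

We fix an ordered graph with vertex set $V$, and we work in the vector space
$\F^V$. For $v\in V$, let $x_v^0$ be the unit vector at $v$, and for $r\in[d]$
let $x_v^r$ be the characteristic vector of $\{w\mid \edg_r(w,v)\}$. For
$X\subseteq V$, let $U_X$ be the span of the $x_v^r$ with $v\in X$ and
$0\le r\le d$. We let
$$\Gamma(X)=U_X\cap U_{V\setminus X},\qquad
\kappa(X)=\dim\Gamma(X)=\dim U_X+\dim U_{V\setminus X}-|V|,$$
and we call $\kappa(X)$ the \emph{cut-rank} of $X$. For an undirected graph it
is twice the cut-rank of Oum and Seymour \cite{OS}. We have
$\kappa(\emptyset)=0$, $\kappa(X)=\kappa(V\setminus X)$ and
$\kappa(\{v\})\le\delta$, and $\kappa$ is submodular:
$$\kappa(X\cap Y)+\kappa(X\cup Y)\le\kappa(X)+\kappa(Y).$$
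In particular $X\cap Y$, $X\cup Y$ and $X\setminus Y$ have cut-rank at most
$\kappa(X)+\kappa(Y)$.

Two vertices of $X$ are in the same \emph{$X$-class} if they have the same
edges to and from each vertex outside $X$.

\begin{lemma}\label{classes}
There are at most $2^{d\kappa(X)}$ $X$-classes.
\end{lemma}

\begin{proof}
Let $\alpha$ be the dimension of the restriction of $U_X$ to the coordinates
outside $X$, and $\beta$ that of the restriction of $U_{V\setminus X}$ to the
coordinates in $X$. Then $\dim U_X=|X|+\alpha$ and
$\dim U_{V\setminus X}=|V\setminus X|+\beta$, so $\kappa(X)=\alpha+\beta$. The
edges entering $v\in X$ from outside are given by $d$ vectors of the first
space. The edges leaving $v$ to the outside are determined by the values at
$v$ of a basis of the second one. This gives at most $2^{d\alpha+\beta}$
classes.
\end{proof}

A formula cannot compare two cut-ranks directly, so we need certificates. Let
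$E=V\times(\F^\delta\setminus\{0\})$, where the element $(v,c)$ carries the
vector $\sum_r c_rx_v^r$. We identify $v$ with the element $(v,(1,0,\dots,0))$,
so that $V\subseteq E$. For $X\subseteq V$, let $\widehat X$ be the set of
elements of $E$ with first component in $X$. For subsets of $E$, let $\spn Z$
denote the span of the vectors carried by $Z$, and let
\begin{align*}
\lambda(Z)&=\dim\bigl(\spn Z\cap\spn{E\setminus Z}\bigr),\\
\link_T(A,B)&=\dim\bigl(\spn{A\cup T}\cap\spn{B\cup T}\bigr)-\dim\spn T.
\end{align*}
The function $\lambda$ is symmetric and submodular, and
$\lambda(\widehat X)=\kappa(X)$. Vectors are subsets of $V$, subsets of $E$
are tuples of subsets of $V$, and parity is definable from the order. Hence
membership in a span and linear independence modulo a span are expressible.
This use of linear algebra is in the spirit of Courcelle and Oum \cite{CO}.

If $A\subseteq Z\subseteq E\setminus B$, then for every $T\subseteq E$,
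\begin{equation}\label{inclusion}
\spn{A\cup T}\cap\spn{B\cup T}\subseteq
\bigl(\spn Z\cap\spn{E\setminus Z}\bigr)+\spn T.
\end{equation}
Indeed, a vector on the left can be written $y+t'=y'+t$ with $y\in\spn Z$,
$y'\in\spn{E\setminus Z}$, $t\in\spn{T\cap Z}$ and $t'\in\spn{T\setminus Z}$,
and then $y+t=y'+t'$ lies in $\spn Z\cap\spn{E\setminus Z}$. Thus
$\link_T(A,B)\le\lambda(Z)$. Tutte's linking theorem \cite{Tutte}, applied to
the matroid on $E$, states that this bound is attained.

\begin{theorem}[Tutte]\label{tutte}
If $A,B\subseteq E$ are disjoint, then
$$\min\{\lambda(Z)\mid A\subseteq Z\subseteq E\setminus B\}
=\max\{\link_T(A,B)\mid T\subseteq E\}.$$
\end{theorem}

\begin{lemma}\label{rounding}
For each $Z\subseteq E$ there is $Y\subseteq V$ with $\kappa(Y)\le\lambda(Z)$,
such that $Y$ contains each $v$ with $\widehat{\{v\}}\subseteq Z$ and no $v$
with $\widehat{\{v\}}\cap Z=\emptyset$, and such that $Y$ differs from
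$Z\cap V$ in at most $\lambda(Z)$ vertices.
\end{lemma}

\begin{proof}
Let $Y$ be the set of $v$ such that $\{c\mid(v,c)\in Z\}$ spans $\F^\delta$.
The complement of a proper subspace spans the whole space. Hence
$U_Y\subseteq\spn Z$ and $U_{V\setminus Y}\subseteq\spn{E\setminus Z}$, so that
$\kappa(Y)\le\lambda(Z)$. If $Y$ and $Z\cap V$ differ at $v$, then
$x_v^0\in\spn Z\cap\spn{E\setminus Z}$, and these unit vectors are linearly
independent.
\end{proof}

The \emph{trace} of $Y$ on $P$ is $Y\cap P$. We say that $Y\subseteq V$ is
\emph{$P$-minimum} if it has the least cut-rank among the subsets of $V$ with
the same trace on $P$.

\begin{lemma}\label{minimum}
There is a formula expressing that $Y$ is $P$-minimum.
\end{lemma}

\begin{proof}
Let $A=\widehat{Y\cap P}$ and $B=\widehat{P\setminus Y}$. By
Lemma~\ref{rounding} and Theorem~\ref{tutte}, $Y$ is $P$-minimum if and only
if $\link_T(A,B)=\kappa(Y)$ for some $T$. By (\ref{inclusion}) with
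$Z=\widehat Y$, this equality holds exactly when
$\Gamma(Y)\subseteq\spn{A\cup T}\cap\spn{B\cup T}$ and
$\Gamma(Y)\cap\spn T=\{0\}$. These conditions are expressible.
\end{proof}

\section{A definable decomposition of all ordered graphs}
\label{sec:decomposition}

A \emph{decomposition} of a graph is a family of non-empty subsets of $V$,
called \emph{nodes}, which contains $V$ and all singletons, and in which any
two nodes are disjoint or comparable. The \emph{children} of a node are the
maximal nodes strictly contained in it. The children of a node that is not a
singleton form a partition of it in at least two parts.

\begin{theorem}\label{decomposition}
There are a formula and an elementary function $g$, depending only on $d$,
such that in every ordered graph the sets satisfying the formula form a
decomposition with the following properties.
\begin{itemize}
\item[(1)] A node $C$ has at most $g(\kappa(C))$ children, and they have
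cut-rank at most $\kappa(C)+\delta$.
\item[(2)] If $C$ is a node and $Y\subseteq V$ has cut-rank $i$, then one of
$C\cap Y$ and $C\setminus Y$ is covered by at most $g(i)$ nodes, which are
contained in $C$ and have cut-rank at most $2i+\delta$.
\end{itemize}
\end{theorem}

The point of (2) is that its bounds do not depend on $C$.

\subsection{Tight sets and cells}

By submodularity, the $P$-minimum sets with a given trace on $P$ are closed
under union. We call the largest one \emph{$P$-tight}. If $P\subseteq Q$, a
$P$-tight set is also $Q$-tight.

Let $\Pi_P$ be the partition of $V$ in which the vertices of $P$ are
singletons, and two vertices outside $P$ are together if no $P$-tight set
contains exactly one of them. Its members are called \emph{cells}. Then
$\Pi_\emptyset=\{V\}$, and $\Pi_Q$ refines $\Pi_P$ when $P\subseteq Q$. Let
$b(i)=2^{2^{2i^2}}$.

\begin{lemma}\label{cells}
Let $X$ be disjoint from $P$. Then $X$ meets at most $b(\kappa(X))$ cells of
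$\Pi_P$, and $\kappa(X\cap D)\le\kappa(X)$ for each such cell $D$.
\end{lemma}

\begin{proof}
If $Y$ is $P$-minimum, then $\kappa(X\cup Y)\ge\kappa(Y)$, because the two
sets have the same trace on $P$. By submodularity,
$\kappa(X\cap Y)\le\kappa(X)$. Tight sets and their complements are
$P$-minimum, and $X\cap D$ is obtained from $X$ by intersecting it
successively with such sets. This proves the second assertion.

Let $Y$ be $P$-tight, and let $B=Y\setminus X$ and $B'=V\setminus(X\cup Y)$.
Then $Y\cap X$ is the largest set $A\subseteq X$ that minimizes
$\kappa(A\cup B)$. Up to an additive term that does not depend on $A$, this
quantity is
$$\dim U_A+\dim U_{X\setminus A}-\dim(U_A\cap U_B)
-\dim(U_{X\setminus A}\cap U_{B'}).$$
Both intersections are contained in $\Gamma(X)$. So $Y\cap X$ is determined by
the two subspaces $U_B\cap\Gamma(X)$ and $U_{B'}\cap\Gamma(X)$. A space of
dimension $i$ has at most $2^{i^2}$ subspaces. The tight sets therefore have
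at most $2^{2\kappa(X)^2}$ traces on $X$, which proves the first assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{decomposition}}

A \emph{prefix} is an initial segment of $(V,<)$. The nodes are the cells of
the partitions $\Pi_P$, where $P$ ranges over the prefixes. They form a
decomposition, which is definable by Lemma~\ref{minimum}. We let
$g(i)=(i+1)(b(2i+\delta)+1)$.

Both properties are trivial for singletons. Let $C$ be another node, and let
$P$ be the largest prefix such that $C\in\Pi_P$. Then $C$ is disjoint from
$P$.

\paragraph{Property (1)}
Let $v$ be the first vertex outside $P$. The children of $C$ are the cells of
$\Pi_{P\cup\{v\}}$ contained in $C$. Apart from $\{v\}$, they are contained in
$C\setminus\{v\}$. This set is disjoint from $P\cup\{v\}$ and has cut-rank at
most $\kappa(C)+\delta$, so Lemma~\ref{cells} applies.

\paragraph{Property (2)}
Let $K$ and $K'$ be the $P$-tight sets with traces $P\cap Y$ and
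$P\setminus Y$. They have cut-rank at most $i$, and each of them contains $C$
or is disjoint from it. Suppose that both contain $C$. As $K\cap K'$ is
disjoint from $P$, Lemma~\ref{cells} gives
$\kappa(C)\le\kappa(K\cap K')\le 2i$, and $C$ itself is the required cover.
Otherwise, replacing $Y$ by its complement if necessary, we may assume that
$C\cap K=\emptyset$. We show how to cover $C\cap Y$.

For each prefix $Q\supseteq P$, let $K_Q$ be the $Q$-tight set with trace
$Y\cap Q$. The integer $\kappa(K_Q)$ is at most $i$, and it does not decrease
when $Q$ grows. Let $Q_0=P$, and let $Q_1\subset\dots\subset Q_s$ be the
prefixes at which it strictly increases, so that $s\le i$. Write
$K_j=K_{Q_j}$, and let $v_j=\max Q_j$ for $j\ge1$.

If $Q\supseteq Q_j$ and $\kappa(K_Q)=\kappa(K_j)$, then $K_Q$ is
$Q_j$-minimum and has the same trace on $Q_j$ as $K_j$. Hence
$$Y\cap Q\subseteq K_Q\subseteq K_j.$$
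Taking $Q=V$, we get $Y\subseteq K_s$. Taking $Q=Q_j\setminus\{v_j\}$ and the
index $j-1$, we get $K_j\cap Q_j=Y\cap Q_j\subseteq K_{j-1}\cup\{v_j\}$.
Therefore, for $1\le j\le s$, the set
$$X_j=K_j\setminus(K_{j-1}\cup\{v_j\})$$
is disjoint from $Q_j$. It has cut-rank at most $2i+\delta$. It is a union of
cells of $\Pi_{Q_j}$, since $K_j$ and $K_{j-1}$ are both $Q_j$-tight. By
Lemma~\ref{cells}, there are at most $b(2i+\delta)$ of these cells, and they
have cut-rank at most $2i+\delta$. Finally,
$$Y\subseteq K_s\subseteq K_0\cup\bigcup_{j=1}^s\bigl(X_j\cup\{v_j\}\bigr),$$
and $K_0=K$ is disjoint from $C$. So $C\cap Y$ is covered by these cells and
by the singletons $\{v_j\}$. Those that meet $C$ are contained in it, because
$\Pi_{Q_j}$ refines $\Pi_P$. \qed

\begin{remark}\label{coding}
Sets of nodes can be quantified over. If $C$ is not a singleton, let $\nu(C)$
be the least vertex of $C$ outside the child that contains $\min C$. Then $C$
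is the parent of the largest node with least element $\nu(C)$. Thus $\nu$ is a
definable injection, and a set of nodes is described by two sets of vertices,
one of them for the singletons.
\end{remark}

\section{Counting on unbreakable sets}\label{sec:counting}

A set $S\subseteq V$ is \emph{$f$-unbreakable} if
$$\min(|S\cap Y|,|S\setminus Y|)\le f(\kappa(Y))
\quad\text{for every }Y\subseteq V.$$
A formula $\eta(A,B)$ is \emph{sound} if it implies $|A|=|B|$ in every ordered
graph. It is \emph{complete} on a family of sets if it holds for any two
members of the family that have the same cardinality.

\begin{theorem}\label{counting}
For every elementary function $f$, there is a sound formula which, in every
ordered graph, is complete on the subsets of each $f$-unbreakable set.
\end{theorem}

\subsection{Counting systems}

We fix an $f$-unbreakable set $S$, with $N$ elements. The formulas and the
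constants below depend only on $f$ and $d$. The formulas may have $S$ as a
parameter. They are sound for all its values, so that it can be existentially
quantified at the end. Intervals are intervals of the ordered set $S$. We let
$\ell(n)=\lceil\log_2(n+1)\rceil$ be the number of binary digits of $n$.

A \emph{counting system with bound $F$} consists of a sound formula $\eta$ and
of a family $\calI$ of subsets of $S$, closed under subsets, such that $\eta$
is complete on $\calI$ and such that, for $n\geq 1$, each subset of $S$ with
at least $F(n)$ elements contains a member of $\calI$ with $n$ elements. The
family $\calI$ need not be definable.

We say that $B$ is a \emph{copy} of $A$ if the relation
$\eta(A_{\le x},B_{\le y})$ is a bijection from $A$ to $B$. Here $A_{\le x}$
is the set of elements of $A$ up to $x$. By soundness, this bijection is the
increasing one. Any two members of $\calI$ of equal size are copies of each
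other. A subset of an $n$-element set is read as a number with $n$ binary
digits. Equality and the successor relation between numbers written on copies
of one set are expressible.

\begin{lemma}\label{base}
There is a counting system with an elementary bound.
\end{lemma}

\begin{proof}
Let $f'(i)=f(i)+i$. Call $Z\subseteq E$ \emph{light} if $|Z\cap S|\le N/2$. By
Lemma~\ref{rounding}, a light set satisfies $|Z\cap S|\le f'(\lambda(Z))$. Let
$$\calI=\{I\subseteq S\mid |I\cap Z|\le\lambda(Z)
\text{ for every light }Z\}.$$
Let $\eta(A,B)$ state that, for some $T\subseteq E$, the sets
$A'=A\setminus B$ and $B'=B\setminus A$ are both linearly independent modulo
$\spn T$, and $\spn{A'\cup T}=\spn{B'\cup T}$. This formula is sound.

Let $A,B\in\calI$ have the same size. If $A'\subseteq Z\subseteq E\setminus
B'$, then $Z$ or its complement is light, so $\lambda(Z)\ge|A'|=|B'|$. By
Theorem~\ref{tutte}, $\link_T(A',B')\ge|A'|$ for some $T$, and this $T$
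witnesses $\eta(A,B)$.

Now let $A\subseteq S$, let $I$ be a maximal subset of $A$ in $\calI$, and let
$n=|I|$. We claim that $|A|\le n+4f'(n)$. This is clear if $N<4f'(n)$, so we
assume the opposite. Call a light set $Z$ \emph{saturated} if
$\lambda(Z)=|I\cap Z|$. Such a set satisfies $|Z\cap S|\le f'(n)\le N/4$. If
$Z$ and $Z'$ are saturated, their union and their intersection are therefore
light, and
$$\lambda(Z\cup Z')\le|I\cap Z|+|I\cap Z'|-|I\cap Z\cap Z'|
=|I\cap(Z\cup Z')|.$$
So the union of all saturated sets is saturated. By maximality of $I$, every
element of $A\setminus I$ lies in a saturated set. Hence
$|A\setminus I|\le f'(n)$, and the claim follows. Since $F(n)=n+4f'(n)$ is
strictly increasing, it is a bound for our system.
\end{proof}

\begin{lemma}\label{amplify}
There are a constant $n_0\geq 1$ and a counting system whose bound satisfies
$F(n)\le n^2$ for $n\ge n_0$.
\end{lemma}

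\begin{proof}
We turn a system $(\eta,\calI)$ with bound $F$ into a system $(\eta',\calI')$
with bound $F'(n)=n\,F(\ell(n))$.

A set $A=\{a_1<\dots<a_n\}$ is in $\calI'$ if there are \emph{blocks}
$I_1,\dots,I_n\in\calI$, each of size $\ell(n)$, such that $a_j=\min I_j$ and
$\max I_j<a_{j+1}$. This family is closed under subsets, because blocks can be
dropped and shortened. A set of size $F'(n)$ splits into $n$ consecutive parts
of size $F(\ell(n))$, each of which contains a block. So $F'$ is a bound.

The formula $\eta'(A,B)$ holds if $A$ and $B$ are both empty. Otherwise it
guesses the union of a sequence of blocks for $A$, the blocks being delimited
by the elements of $A$, and likewise for $B$. It checks that all blocks are
copies of the first block of $A$. It guesses a number on each block, and
checks that along each sequence the numbers start at $1$ and increase by $1$,
and that the two last numbers are equal. This formula is sound, and it is
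complete on $\calI'$.

Starting from Lemma~\ref{base}, $j$ applications give the bound
$$n\cdot\ell(n)\cdot\ell^2(n)\cdots\ell^{j-1}(n)\cdot F(\ell^j(n)),$$
where exponents denote iteration. As $F$ is elementary, there is a $j$ for
which this is at most $n^2$ for all large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{counting}}

Let $(\eta,\calI)$ and $n_0$ be given by Lemma~\ref{amplify}. Sets of bounded
size can be compared by a first-order formula, so we may assume that $N$
exceeds any given constant. Choose $W\in\calI$ with $\lfloor\sqrt N\rfloor$
elements, and let $W_s$ be the set of its first $s$ elements. Since $\eta$ is
complete on the subsets of $W$, addition is definable on $W$, and so is
multiplication (see the appendix). We first give each element of $S$ a short
address that can be written on $W$.

\paragraph{Addresses}
Let $n_0\le s\le\ell(N)$. Cut $S$, from left to right, into successive
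shortest intervals that contain a copy of $W_s$, leaving a remainder that
contains none. This partition is definable from $W_s$. Each interval of $s^2$
elements contains a copy of $W_s$, and hence it contains the last element of
one of the parts, other than the remainder. For $x\in S$, let $m_s(x)$ be the
number of these last elements that are at most $x$.

The binary digits of $m_s(x)\bmod 2^s$ are definable from $x$ and $W_s$, by a
formula that does not depend on $s$. It chooses a copy of $W_s$ in each part,
writes on these copies the numbers $1,2,3,\dots$ modulo $2^s$, and reads the
number in the last part that ends at or before $x$ (or $0$ if there is none).

Let $n_1$ be a constant such that $\ell(n)\ge n_0$ and $\ell(n)^2\le n$ for
all $n\ge n_1$. The \emph{address} of $x$ consists of its position in $S$
modulo $n_1$, and of the numbers $m_s(x)\bmod2^s$ for $n_0\le s\le\ell(N)$.

Distinct elements $x<y$ have distinct addresses. Indeed, let $n$ be the
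difference of their positions. If $n<n_1$, the first components differ.
Otherwise let $s=\ell(n)$. Then $s^2\le n<2^s$, so that
$1\le m_s(y)-m_s(x)<2^s$.

\paragraph{Sets of size at most $\lceil N^{1/3}\rceil$}
An address fits into a record of $\ell(N)+1$ fields of $\ell(N)$ bits, field
$0$ holding its first component and field $s$ holding $m_s(x)\bmod 2^s$. For
large $N$, a subset of $W$ can encode a list of $\lceil N^{1/3}\rceil$
records. Using arithmetic on $W$, a formula with parameters $W$ and $\ell(N)$
can state that the $j$-th record of a list is the address of $x$.

Let $\eta_1(A,B)$ state that there exist values of these parameters, a length
and two lists of that length, such that the relation
\begin{quote}
for some $j$, the $j$-th record of the first list is the address of $x$ and
the $j$-th record of the second list is the address of $y$
\end{quote}
is a bijection from $A$ to $B$. This formula is sound, whatever values the
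parameters take, because it checks that a relation is a bijection. It is
complete on the subsets of $S$ of size at most $\lceil N^{1/3}\rceil$, as one
can list the addresses of the elements of $A$ and of $B$.

\paragraph{All subsets}
Suppose that a sound formula is complete on the subsets of $S$ of size at most
$n$. We obtain one that is complete up to size $n^2$. It splits each of two
non-empty sets $A$ and $B$ into consecutive parts, and it uses the given
formula to check three things: the two sets of first elements of the parts
have the same size; all parts of $A$ and $B$, except the two last ones, have
the same size; and the two last parts have the same size. Applying this twice
to $\eta_1$ gives the theorem. \qed

\begin{remark}\label{arith}
For a sound formula $\eta$, completeness on the subsets of a set $S$ is
expressible: each subset of $S$ must be related to some initial segment of
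$S$, and any two subsets related to the same initial segment must be related
to each other. When this holds, addition on $S$ is definable. For a constant
$c$, the cardinalities of subsets of $S\times[c]$ can then be compared too,
since they are sums of $c$ numbers not exceeding $|S|$.
\end{remark}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{From sentences to automata}

This direction is the composition method (see \cite{C10,CE}), with attention
to the cost of a transition. Let $\phi$ define $L$ order-invariantly. By the
usual elimination of first-order variables, we may assume that $\phi$ consists
of $q$ set quantifiers on variables $X_1,\dots,X_q$, followed by a Boolean
combination of formulas $\exists x\exists y\,\chi$ with $\chi$
quantifier-free.

The \emph{atomic type} of a pair of vertices, in an ordered $k$-graph with $q$
distinguished sets, records their relative order, the edges and loops on them,
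their ports, and the sets that contain them. There are $s_q(k)=ck^2$ formal
atomic types, for a constant $c$. For $j<q$ let $s_j(k)=2^{s_{j+1}(k)}$. We
read a word of length $s_q(k)$ as a set of atomic types, and a word of length
$s_j(k)$, $j<q$, as a set of words of length $s_{j+1}(k)$. Let
$\tau_q(H,X_1,\dots,X_q)$ be the set of atomic types of the pairs of vertices
of $H$, equal or not, and let
$$\tau_j(H,X_1,\dots,X_j)=
\{\tau_{j+1}(H,X_1,\dots,X_j,X)\mid X\subseteq V(H)\}.$$
The word $\tau_0(H)$ has elementary length $e(k)=s_0(k)$, and for $k=1$ it
determines the truth of $\phi$.

Order $\sigma(H_1,\dots,H_m)$ by concatenating the orders of the $H_i$. Its
word $\tau_q$ is a function $\mu_q(\sigma;b_1,\dots,b_m)$ of the words
$\tau_q$ of the arguments, and this function is computable in logarithmic
space. Indeed, a pair inside some $H_i$ only has its ports renamed, and the
type of a pair taken in two different arguments is determined by $\sigma$ and
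by the types of the two vertices. A subset of $\sigma(H_1,\dots,H_m)$ is a
tuple of subsets of the $H_i$. So its word $\tau_j$ is given by
$$\mu_j(\sigma;a_1,\dots,a_m)=
\{\mu_{j+1}(\sigma;b_1,\dots,b_m)\mid b_1\in a_1,\dots,b_m\in a_m\}.$$

We take $\mu_0$ as the transition mapping. The equality
$a=\mu_j(\sigma;a_1,\dots,a_m)$ means that a word $b$ is in $a$ if and only if
there are $b_i\in a_i$ with $b=\mu_{j+1}(\sigma;b_1,\dots,b_m)$. The words
$b_1,\dots,b_m,b$ fit together in the domain of the structure that describes
the transition. By downward induction on $j$, the transitions are in $\LH$.
The state reached on a term is $\tau_0$ of its value, for some order. Since
$\phi$ is order-invariant, this efficient automaton recognizes $L$.

\subsection{From automata to sentences}

Consider an efficient automaton that recognizes $L$. By Lemma~\ref{LH}, its
transitions are defined by an MS sentence $\psi$ with addition. Let $c=e(1)$,
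and let $\theta$ be an elementary function such that $\theta(i)\ge e(k)$ for
all $k\le2^{di}$. Graphs with one vertex are treated directly. Let $G$ be any
other ordered graph, with the decomposition of Theorem~\ref{decomposition}.

\paragraph{Markings and terms}
For a node $C$, let $R(C)$ be the set of least elements of the $C$-classes,
and let $k_C=|R(C)|$. We make the subgraph induced by $C$ into a $k_C$-graph
$G_C$, by giving port $p$ to the class of the $p$-th element of $R(C)$. Thus
$G_V=G$, and $e(k_C)\le\theta(\kappa(C))$ by Lemma~\ref{classes}.

A \emph{marking} is a set of nodes that contains $V$ and all singletons. If
the node $C$ is not a singleton, let $\Phi(C)$ be the set of maximal marked
nodes strictly contained in $C$. They form a partition of $C$, and we order
them by their least elements. For a singleton, let $\Phi(C)=\{C\}$.

Let $C$ be marked and not a singleton, with $\Phi(C)=\{D_1,\dots,D_m\}$. The
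edges between two different $D_i$ depend only on the classes of their ends,
and each $D_i$-class is contained in a $C$-class. Hence
$$G_C=\sigma_C(G_{D_1},\dots,G_{D_m})$$
for a substitution $\sigma_C$, which can be read off the sets $R(D_i)$ and
$R(C)$. Every marking thus gives a term with value $G$.

We will write the state of a marked node $D$ on the members of $\Phi(D)$.
Everything needed to check the transition at $C$ then lies in the set
$$S(C)=\bigcup_{D\in\Phi(C)}
\Bigl(R(D)\cup\{\min D'\mid D'\in\Phi(D)\}\Bigr).$$
Note that $S(C)$ contains $R(C)$, and also $\min D$ for each $D\in\Phi(C)$.

\paragraph{The canonical marking}
We define a marking from the leaves upwards. A node $C$ other than $V$ and the
singletons is marked if and only if $|\Phi(C)|\ge\theta(\kappa(C))$.

\begin{lemma}\label{unbreakable}
There is an elementary function $f$, independent of $G$, such that in the
canonical marking $S(C)$ is $f$-unbreakable for every marked node $C$ that is
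not a singleton.
\end{lemma}

\begin{proof}
Let $B$ be a node with $\kappa(B)\le j$. Each child of $B$ is marked, or
contains fewer than $\theta(j+\delta)$ members of $\Phi(B)$. By
Theorem~\ref{decomposition}(1),
$$|\Phi(B)|\le u(j):=g(j)\,\theta(j+\delta).$$
Since nodes other than singletons have at least two children, the members of
$\Phi(B)$ are at depth at most $u(j)$ below $B$. So they have cut-rank at most
$u'(j):=j+\delta u(j)$.

Suppose now that $B\subseteq C$. We bound $|B\cap S(C)|$ in terms of $j$.

\smallskip\noindent\textbf{Case 1}. $B$ is contained in some $D\in\Phi(C)$.
Vertices in the same $B$-class are in the same $D$-class, so
$|B\cap R(D)|\le2^{dj}$. Either $B$ is contained in one member of $\Phi(D)$,
or the members of $\Phi(D)$ that meet $B$ are those of $\Phi(B)$. Hence
$|B\cap S(C)|\le w_0(j):=2^{dj}+u(j)$.

\smallskip\noindent\textbf{Case 2}. Otherwise, the members of $\Phi(C)$ that
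meet $B$ are those of $\Phi(B)$. Applying Case 1 to each of them gives
$|B\cap S(C)|\le w(j):=u(j)\,w_0(u'(j))$.

\smallskip
The bound $w(j)$ holds in both cases. Let $Y$ have cut-rank $i$. By
Theorem~\ref{decomposition}(2), one of $S(C)\cap Y$ and $S(C)\setminus Y$ has
at most $f(i):=g(i)\,w(2i+\delta)$ elements.
\end{proof}

Let $\eta$ be the formula given by Theorem~\ref{counting} for this function
$f$.

\paragraph{Writing a run}
Consider again an arbitrary marking. The \emph{slots} of a marked node $D$ are
the pairs $(\min D',r)$ with $D'\in\Phi(D)$ and $r\in[c]$, in lexicographic
order. A \emph{labelling} puts $0$, $1$ or a blank in each slot of each marked
node $D$ that is not a singleton. Deleting the blanks gives a word $a_D$. If
$D$ is a singleton, its $c$ slots hold the state $a_D$ of the constant $G_D$.

Each marked node $D'\ne V$ belongs to $\Phi(D)$ for exactly one marked node
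$D$ that is not a singleton. A labelling therefore amounts to $c$ symbols per
node. By Remark~\ref{coding}, a sentence can quantify over markings and
labellings.

\paragraph{Checking a transition}
Let $C$ be marked and not a singleton, with $\Phi(C)=\{D_1,\dots,D_m\}$. We
construct a formula stating that
\begin{itemize}
\item[(a)] $\eta$ is complete on the subsets of $S(C)$, and
\item[(b)] the words $a_{D_i}$ are states of sorts $k_{D_i}$, and the
transition of $\sigma_C$ maps them to $a_C$.
\end{itemize}
Condition (a) is expressible by Remark~\ref{arith}, and we assume that it
holds. The slots of the $D_i$ are disjoint subsets of $S(C)\times[c]$, and the
slots of $C$ are placed in a second copy of this set. The non-blank slots are
then the positions of the word $a_{D_1}\cdots a_{D_m}a_C$. Their order, their
letters and the beginnings of the factors are definable.

By Remark~\ref{arith}, we can compare the cardinalities of sets of such
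positions, with each other and with those of subsets of $S(C)$. This defines
addition on positions. For $D\in\{D_1,\dots,D_m,C\}$, it lets us check that
$|a_D|\ge k_D$, and match the $p$-th position of $a_D$ with the $p$-th element
of $R(D)$. Through this matching, the relations $J_r$ of $\sigma_C$ are given
by the edges of $G$, and $\rho$ is given by the $C$-classes. Thus the
structure $T(\sigma_C;a_{D_1},\dots,a_{D_m};a_C)$, with its addition, is MS
definable in $2c$ copies of $G$. The translation of $\psi$ through this
definition \cite{CE} expresses (b).

\paragraph{The sentence}
Let $\phi$ state that there exist a marking and a labelling such that (a) and
(b) hold for each marked node that is not a singleton, and such that $a_V$ is
one of the finitely many accepting states.

If $\phi$ holds, the words $a_D$ form an accepting run on a term with value
$G$, so $G\in L$. Conversely, let $G\in L$ and take the canonical marking.
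Each marked node $D$ has at least $e(k_D)$ slots. This follows from the
definition of the marking, except for $V$ and the singletons, for which
$k_D=1$ and $e(1)=c$. So the run of the automaton on the associated term can
be written as a labelling. This run is accepting and satisfies (b). Condition
(a) holds by Lemma~\ref{unbreakable} and Theorem~\ref{counting}.

Hence $(G,<)\models\phi$ if and only if $G\in L$, whatever the order. \qed

\section{Consequences}\label{sec:consequences}

\subsection{Variants of the logic}

The \emph{incidence graph} of a directed graph has its vertices and its edges
as elements, with two relations linking an edge to its origin and to its end.
MS logic on incidence graphs is the logic $MS_2$, with edge set
quantifications. Theorem~\ref{main}, with $d=2$, therefore characterizes
order-invariant $MS_2$ logic as well. In some cases invariance disappears from
the statement.

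\begin{corollary}
\begin{itemize}
\item[(1)] A set of graphs in which $\edg_1$ is a linear order is MS definable
if and only if it is efficiently recognizable.
\item[(2)] A set of undirected loop-free planar graphs is CMS definable if and
only if it is efficiently recognizable. The same holds for a set of such
graphs, planar or not, that exclude a fixed $K_{3,n}$ as a minor.
\end{itemize}
\end{corollary}

\begin{proof}
For (1), use $\edg_1$ as the order. For (2), Elberfeld, Frickenschmidt and
Grohe \cite{EFG} prove that order-invariant MS logic and CMS logic have the
same expressive power on the graphs without a $K_{3,n}$ minor. This class is
MS definable, and for $n=3$ it contains the planar graphs.
\end{proof}

On highly connected graphs, only the complexity bound remains.

\begin{corollary}
Let $f$ be elementary, and let $L$ be a set of graphs whose vertex sets are
$f$-unbreakable. Then $L$ is order-invariantly definable if and only if it is
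in $\LH$.
\end{corollary}

\begin{proof}
Definable sets are in $\LH$. For the converse, state that the formula of
Theorem~\ref{counting} is complete on the subsets of $V$, and use the
resulting addition in the sentence given by Lemma~\ref{LH}.
\end{proof}

\subsection{A criterion of Myhill--Nerode type}

The next result proves definability without exhibiting either a formula or an
automaton.

\begin{theorem}\label{nerode}
Let $L$ be a set of graphs in $\LH$. Suppose that, for some elementary
function $r$, every $k$-graph is $L$-equivalent to a $k$-graph with at most
$r(k)$ vertices. Then $L$ is order-invariantly definable.
\end{theorem}

\begin{proof}
In a test $H\mapsto\sigma(H,K)$ for $k$-graphs, ports of $K$ that $\sigma$
treats alike can be merged, so that $2^{2dk}$ ports suffice. We may then
replace $K$ by an equivalent graph with at most $r(2^{2dk})$ vertices. Call
such tests, and the unary one, \emph{small}. They suffice to decide
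$L$-equivalence.

Let $e$ be a tower of exponentials of fixed height, so large that the words of
length $e(k)$ can describe, by adjacency matrices and lists of ports, all
small tests and all $k$-graphs with at most $r(k)$ vertices. Each such word
$a$ denotes a $k$-graph $H_a$ with at most $e(k)$ vertices, a default one if
$a$ is malformed. Let the transition of $\sigma$ map $a_1,\dots,a_m$ to the
lexicographically least $a$ such that $H_a$ is $L$-equivalent to
$\sigma(H_{a_1},\dots,H_{a_m})$. Constants are treated in the same way, and
$a$ is accepting if $H_a\in L$. The state reached on a term denotes a graph
equivalent to its value, so this automaton recognizes $L$.

To check a transition described by a structure with $n$ elements, we quantify
over smaller words and over small tests, which takes $O(n)$ bits. We then ask
whether certain graphs with $O(n)$ vertices, computable in logarithmic space,
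are in $L$. So the automaton is efficient, and Theorem~\ref{main} applies.
\end{proof}

\begin{remark}\label{sharp}
Suppose that the vertex sets of the graphs of $L$ are $f$-unbreakable, for a
non-decreasing $f$. A $k$-graph $H$ has cut-rank at most $\delta k$ in
$\sigma(H,K)$. So if $\sigma(H,K)\in L$, then $H$ or $K$ has at most
$f(\delta k)$ vertices. The class of a larger $H$ is thus determined by
finitely many tests. Hence $L$ is recognized by an automaton, with states of
elementary length if $f$ is elementary.

In a grid, a cut of rank $i$ is crossed by $O(i)$ edges. So the above applies,
with a quadratic $f$, to each of the uncountably many sets of square grids:
the bound on states does not imply definability. It also applies, for some
$f$, to the grids with $j$ rows whose number of columns is a tower of $j$
twos, horizontal and vertical edges being two relations. This set is
recognizable and decidable in logarithmic space. But the left parts of such a
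grid are pairwise inequivalent $(j+1)$-graphs, so the number of classes is not
elementary and the set is not definable.
\end{remark}

\subsection{Edge set quantifications on graphs without $\Khh$}

Let $d=1$, and let $\Khh$ be the complete bipartite graph with $h$ vertices on
each side and all edges directed from one side to the other. On uniformly
sparse graphs, edge set quantifications can be eliminated. Courcelle and Weil
\cite[Section 6.4]{CW} raise the problem of extending this to graphs without a
subgraph $\Khh$. We show that, in the presence of an order, a negative answer
would separate complexity classes. The proof uses both directions of
Theorem~\ref{main}, and a form of the expansions of \cite[Section 6.1]{CW}.

\begin{theorem}\label{bicliques}
If $\NL=\NP$, then every $MS_2$-definable set of graphs without $\Khh$ is
order-invariantly definable with vertex set quantifications only.
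\end{theorem}

\begin{proof}
Let $L$ be such a set, and let $\calB$ be an efficient automaton for the set
of incidence graphs of its members. The hypothesis implies that the polynomial
hierarchy is equal to $\NL$. So it suffices to recognize $L$ with states of
elementary length and transitions in the polynomial hierarchy.

A port of a $k$-graph $H$ is \emph{large} if it has at least $h$ vertices, and
\emph{small} otherwise. A \emph{profile} $\alpha$ gives two integers less than
$h$ to each large port $p$. The graph $H_\alpha$ is obtained by adding that
many new vertices with edges from, respectively to, all vertices of $p$. The
new vertices and the vertices in small ports are called \emph{sources}. They
receive distinct numbers in $[2hk]$, determined by their port and, for small
ports, by their order in the term. Let $I(H,\alpha)$ be the incidence graph of
$H_\alpha$ with the sources deleted. Its vertices keep their ports, and each
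edge gets a port that tells which sources, if any, are its origin and its end.
This is a $k'$-graph with $k'=k+(2hk+1)^2$, unless it is empty.

The state on a term with value $H$ records the sizes of the ports up to $h$.
For each profile $\alpha$, it also records the state of $\calB$ on some term
for $I(H,\alpha)$, or the fact that this graph is empty, or a symbol $\bot$,
which is allowed only if $H_\alpha$ contains $\Khh$. We pad these data to a
length that is a tower of exponentials of fixed height in $k$. For $k=1$ and
the zero profile, they determine whether $H\in L$.

Let $H=\sigma(H_1,\dots,H_m)$, and fix $\alpha$. If a large port of some $H_i$
has, in $H_\alpha$, at least $h$ in-neighbours or $h$ out-neighbours outside
$H_i$, we record $\bot$. Otherwise these neighbours are sources of the other
$H_j$ or new vertices, and their numbers form a profile $\alpha_i$ of $H_i$.
Then $H_\alpha$ is obtained from the graphs $(H_i)_{\alpha_i}$ and from its
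own new vertices, by identifying each new vertex of $(H_i)_{\alpha_i}$ with
the neighbour that it stands for, and by adding edges between sources. Two
identified vertices of $(H_i)_{\alpha_i}$ are not adjacent, and have no common
in-neighbour or out-neighbour. So a subgraph $\Khh$ survives, and we may
record $\bot$ if it is recorded for some $(H_i,\alpha_i)$.

In the remaining case, $I(H,\alpha)$ is empty or results from a substitution.
Its arguments are the non-empty graphs $I(H_i,\alpha_i)$, a one-vertex graph
for each added edge, and a one-vertex graph for each vertex that ceases to be
a source. This substitution is computed in polynomial time from $\sigma$,
$\alpha$ and the sizes of the ports, and we apply to it the transition of
$\calB$. There are fewer profiles than letters in a state, so the whole
transition is in the polynomial hierarchy.
\end{proof}

\section{Conclusion}

We have shown that order-invariant definability, on the class of all finite
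graphs, amounts to recognizability with two resource bounds. One bound limits
the information that crosses a cut, and the other limits the computation
performed where there is no cut. The requirement that an automaton give the
same answer on all terms for a graph is a semantic one, like order-invariance,
and the theorem does not provide a decidable syntax for the logic. We leave
three questions open.

\medskip
\noindent$\bullet$\enspace Which further condition on efficient automata
characterizes CMS logic on all graphs? It must restrict the way in which an
automaton counts interchangeable parts of a graph.

\medskip
\noindent$\bullet$\enspace Does Theorem~\ref{main} hold for relations of arity
greater than two, without passing to incidence graphs? Our proof needs a
submodular measure of cuts with a definable linking theorem.

\medskip
\noindent$\bullet$\enspace Can the order be removed from the conclusion of
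Theorem~\ref{bicliques}?

\appendix
\section{Addition and the linear-time hierarchy}

We prove Lemma~\ref{LH}, by the argument of Nepomnja\v s\v ci\u\i\ \cite{Nep};
see also More and Olive \cite{MO}. A sentence with addition defines a class in
$\LH$, as its prenex form shows. For the converse it suffices to define every
$\NL$ property.

With addition, the set of multiples of a number is MS definable, and hence so
are divisibility and least common multiples. The identity
$\mathrm{lcm}(x,x+1)=x^2+x$ then gives squaring and multiplication, the few
cases of overflow being handled by splitting the arguments. From addition and
multiplication one defines, in first-order logic, the relation ``the $j$-th
binary digit of $x$ is $1$'' \cite{Imm}.

By a theorem of Immerman \cite{Imm}, an $\NL$ property of ordered structures
with $n\geq 2$ elements is the existence of a path between two fixed nodes in
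a first-order definable directed graph on $r$-tuples, for some constant $r$.
For large $n$, one set can encode a list of $m+1$ tuples, where
$m=\lceil\sqrt n\rceil$, and the entries of the list are definable. There is a
path of length at most $m^{j+1}$ between two tuples if and only if there is
such a list joining them in which consecutive entries are joined by paths of
length at most $m^j$. Since $m^{2r}\ge n^r$, nesting this condition $2r$ times
gives the required sentence. The finitely many small structures are treated
separately.

\end{document}
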